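\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\N{\mathbb N}\def\R{\mathbb R}
\def\one{\mathbf 1}\def\CO{\mathcal O}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}

\title[Local energy decay for systems]{Sharp local energy decay for symmetric hyperbolic systems in long range media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate of local energy decay for the system $E(x)\partial_t v+\sum A_j\partial_j v=0$ on $\R^d$, $d\geq2$, when $\sum A_j\xi_j$ has constant rank and $E$ converges like $|x|^{-\rho}$, $\rho>0$. The rate is $t^{-d}$ in even dimensions and $t^{-d-\rho}$ in odd dimensions. It is optimal for every such system and every $\rho$. The propagation speeds may cross in an arbitrary way, so that crystal optics and anisotropic elasticity are included. At bounded frequencies no geometric condition is needed. When no generalized ray is trapped, the estimates hold at all frequencies without loss of derivatives.
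\end{abstract}

\maketitle

\section{Introduction}

The linear waves of classical physics obey symmetric hyperbolic systems in which the medium enters through a positive matrix $E(x)$, as emphasized by Wilcox \cite{Wi}. We ask how fast these waves leave a bounded region when the medium becomes homogeneous at infinity at a power rate $|x|^{-\rho}$. The answer depends only on $d$ and $\rho$. It is $\<t\>^{-d}$ when $d$ is even, and $\<t\>^{-d-\rho}$ when $d$ is odd.

For media which are homogeneous outside a compact set, the question is classical. We refer to Lax and Phillips \cite{LaPh} and to Va\u{\i}nberg \cite{Va}. In odd dimensions and without trapping, the Huygens principle and the analytic continuation of the resolvent give exponential decay.

Most of what is known for long range media concerns the scalar wave equation. Following Bouclet \cite{Bo}, Bony and H\"afner \cite{BoHa12} used Mourre theory at low frequency to prove the rate $\<t\>^{-d+\varepsilon}$ in the energy norm. Bouclet and Burq \cite{BoBu} removed the $\varepsilon$. Their result is optimal in even dimensions, and they pointed out that the odd dimensional problem remained open. Better rates in odd dimensions are due to Bony and H\"afner \cite{BoHa13} for short range metrics, to Guillarmou, Hassell and Sikora \cite{GuHaSi} for some asymptotically conic ones, and to Fahs and Royer \cite{FaRo} in the long range setting.

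In dimension three, the relation between the decay of the coefficients and that of the waves is known as Price's law. The case $\rho=1$ has been treated by Tataru \cite{Ta} and Hintz \cite{Hi}, other values of $\rho$ by Morgan \cite{Mo} and by Morgan and Wunsch \cite{MoWu}, and the Maxwell field on black hole backgrounds by Metcalfe, Tataru and Tohaneanu \cite{MeTaTo}. In all these works there is a single light cone, and the model at infinity is the Laplacian. In an anisotropic medium, on the other hand, the characteristic variety has several sheets which meet, and the free resolvent is in general not explicit.

Let $A_1,\dots,A_d$ be Hermitian $n\times n$ matrices, $d\geq2$, and put $A(\xi)=\sum A_j\xi_j$. Let $E(x)$ be a smooth Hermitian $n\times n$ matrix. We study
\begin{equation}\label{sys}
E(x)\partial_t v+\sum_{j=1}^d A_j\partial_{x_j}v=0
\end{equation}
under the two assumptions
\begin{gather}
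A(\xi)\text{ has the same rank }m>0\text{ for all }\xi\neq0,\quad\text{and}\quad E(x)\geq C^{-1}I, \tag{H1}\label{H1}\\
\exists\rho>0,\ \forall\alpha\in\N^d\qquad |\partial_x^\alpha(E(x)-I)|\lesssim\<x\>^{-\rho-|\alpha|}. \tag{H2}\label{H2}
\end{gather}
Any other constant positive limit of $E$ can be absorbed in the $A_j$. With $u=E^{1/2}v$ and $D=-i\partial$, the solutions of \eqref{sys} are $u(t)=e^{-itH}u(0)$, where
\[
H=E^{-1/2}A(D)E^{-1/2}
\]
is self-adjoint on $L^2(\R^d;\C^n)$ with domain $E^{1/2}D(A(D))$. Its kernel consists of the static solutions. We write $\Pi_c$ for the projection on the continuous subspace of $H$, $\|\cdot\|$ for the $L^2$ norm and the corresponding operator norm, and $B_r=\{|x|<r\}$. Finally, we set
\[
\kappa=\begin{cases}d&\text{if $d$ is even},\\ d+\rho&\text{if $d$ is odd}.\end{cases}
\]
Our main result concerns bounded frequencies.

\begin{theorem}\label{low}
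Assume \eqref{H1}--\eqref{H2}. Every bounded interval contains finitely many non-zero eigenvalues of $H$, counted with multiplicity. For all $\chi\in C_0^\infty(\R)$ and $s>\kappa$,
\begin{equation}\label{main}
\big\|\<x\>^{-s}e^{-itH}\chi(H)\Pi_c\<x\>^{-s}\big\|\lesssim\<t\>^{-\kappa}.
\end{equation}
\end{theorem}

We record three special cases. In each of them, the coefficients are uniformly positive and converge to their limits as in \eqref{H2}.

\begin{corollary}\label{ex}
Let $\chi\in C_0^\infty(\R)$ and $s>\kappa$.

$i)$ For the Maxwell equations on $\R^3$, with permittivity and permeability tensors converging to arbitrary positive tensors, \eqref{main} holds with $\kappa=3+\rho$.

$ii)$ For linear elasticity on $\R^d$, with a stiffness tensor converging to an arbitrary positive definite one, \eqref{main} holds for the pair formed by the velocity and the stress.

$iii)$ For the operator $P=-\beta\dive(\Gamma\nabla\beta)$ of \cite{BoHa12}, where $\beta\to1$ and $\Gamma\to I_d$,
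\[
\big\|\<x\>^{-s}\cos(t\sqrt P)\chi(P)\<x\>^{-s}\big\|\lesssim\<t\>^{-\kappa},\qquad
\Big\|\<x\>^{-s}\frac{\sin t\sqrt P}{\sqrt P}\chi(P)\<x\>^{-s}\Big\|\lesssim\<t\>^{1-\kappa}.
\]
\end{corollary}

To remove the cut-off $\chi$, we need a notion of ray which makes sense where the speeds cross. Let $p(x,\xi)=E^{-1/2}A(\xi)E^{-1/2}$ and $\Sigma=\{\det(p-1)=0\}$. For $w\in\Sigma$, let $\mathcal V(w)\subset\R^{2d}$ be the convex hull of the vectors
\[
\big(\<\partial_\xi p(w)e,e\>,\,-\<\partial_xp(w)e,e\>\big),\qquad p(w)e=e,\quad|e|=1 .
\]
A \emph{generalized ray} is a locally Lipschitz curve $\gamma:\R\to\Sigma$ such that $\dot\gamma\in\mathcal V(\gamma)$ almost everywhere. Where the eigenvalue has constant multiplicity, $\mathcal V$ reduces to its Hamiltonian vector field and we recover the usual rays. Our non-trapping assumption is
\begin{equation}\tag{H3}\label{H3}
\text{there is no bounded generalized ray.}
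\end{equation}

\begin{theorem}\label{glob}
Assume \eqref{H1}--\eqref{H3}. Then $H$ has finitely many non-zero eigenvalues and, for all $s>\kappa$,
\[
\big\|\<x\>^{-s}e^{-itH}\Pi_c\<x\>^{-s}\big\|\lesssim\<t\>^{-\kappa}.
\]
\end{theorem}

There is no system for which the exponent can be improved.

\begin{theorem}\label{opt}
Let $A$ be as in \eqref{H1} and let $\rho>0$. There exist $E$ satisfying \eqref{H1}--\eqref{H3} and $f,g\in C_0^\infty(\R^d;\C^n)$ such that
\[
\limsup_{t\to+\infty}\ t^{\kappa}\big|\<e^{-itH}\Pi_cf,g\>\big|>0 .
\]
\end{theorem}

\begin{remark}\label{rem}
$i)$ If $pe=e$, then $\<\{p,x\cdot\xi\}e,e\>=\<(E+x\cdot\nabla E)E^{-1/2}e,E^{-1/2}e\>$. Hence \eqref{H3} holds as soon as $E+x\cdot\nabla E\geq C^{-1}I$, whatever the geometry of $\Sigma$.

$ii)$ Theorem \ref{opt} is a statement about the class \eqref{H2}. A particular medium may give a faster decay.

$iii)$ We do not treat obstacles or systems of variable rank. When rays are trapped, we only obtain Theorem \ref{low}. We do not claim that the non-zero eigenvalues are absent, since this would require a unique continuation property for the system.
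\end{remark}

Theorem \ref{glob} is the combination of Theorem \ref{low} with the next result.

\begin{theorem}\label{high}
Assume \eqref{H1}--\eqref{H3}. There exists $\chi\in C_0^\infty(\R)$ such that, for all $s\geq0$,
\[
\big\|\<x\>^{-s}e^{-itH}(1-\chi(H))\<x\>^{-s}\big\|\lesssim\<t\>^{-s}.
\]
\end{theorem}

From \cite{BoHa12} we borrow the dyadic decomposition of the frequencies and the use of the propagation estimate of Hunziker, Sigal and Soffer \cite{HuSiSo} on each piece. Three further ingredients are needed. First, functions of $H$ depend smoothly on $E\in L^\infty$, uniformly in the frequency. This bounds all the commutators at once, although $H$ is not elliptic. Second, an interior estimate supplies the factor $t^{-d}$. It takes the place of the heat kernel bounds of \cite{BoBu}, which are specific to scalar operators. Third, in odd dimensions we build up the medium one dyadic shell at a time. The medium truncated at radius $R$ has no resonance in a disc of radius $c/R$, and an interpolation argument shows that adding the next shell costs only its amplitude $R^{-\rho}$.

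Sections \ref{slow} and \ref{shigh} deal with the low and the high frequencies. Theorem \ref{opt} is proved in Section \ref{sopt}. The interior estimates are independent of the rest of the paper and are proved in Section \ref{sint}.

\section{Low frequency estimates}\label{slow}

\subsection{Abstract setting}

Let $G$ be a self-adjoint operator. A bounded operator $K$ is of class $C^\infty(G)$ if $\sigma\mapsto e^{i\sigma G}Ke^{-i\sigma G}$ is smooth. We write $\ad_GK=[G,K]$. The next statement is a form of the minimal velocity estimate of \cite{HuSiSo}. We recall the argument because we need to control the constants.

\begin{proposition}\label{hss}
Let $K,Q$ be commuting bounded self-adjoint operators of class $C^\infty(G)$. Assume that, for some $c,\hbar>0$ and all $j\in\N$,
\[
\|\ad_G^{j+1}K\|\leq C_j\hbar,\qquad\|\ad_G^jQ\|\leq C_j,\qquad Q\,i[K,G]\,Q\geq3c\hbar\,Q^2 .
\]
Let $k\in\N$, $\Lambda\geq1$, and let $W_1,W_2$ satisfy $QW_i=W_i$, $\|W_i\|\leq C_0$ and $\|G^kW_i\|\leq C_0\Lambda^k$. Then
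\[
\big\|W_2^*e^{-iTK/\hbar}W_1\big\|\leq C\<T/\Lambda\>^{-k},\qquad T\in\R,
\]
where $C$ depends only on $c$, $k$ and the $C_j$.
\end{proposition}

\begin{proof}
Taking adjoints, we may suppose $T\geq1$. Let $v=Qv$ be a unit vector, $v_t=e^{-itK/\hbar}v$, $Y=(G-2ct)/T$ and $Z=i\hbar^{-1}[K,G]$. For $f'\in C_0^\infty(\R)$ and $X$ of class $C^\infty(G)$, Taylor's formula for $e^{-i\sigma Y}Xe^{i\sigma Y}$ gives the standard expansion
\begin{equation}\label{exp}
[X,f(Y)]=\sum_{j=1}^N\frac{(-1)^j}{j!\,T^j}f^{(j)}(Y)\ad_G^jX+\CO\big(T^{-N-1}\|\ad_G^{N+1}X\|\big).
\end{equation}
Take real functions $g,\widetilde g\in C_0^\infty(]-c,-c/2[)$ with $g\neq0$ and $\widetilde g=1$ near $\supp g$, and put $f(y)=\int_y^\infty g^2$. By \eqref{exp}, $\phi(Y)X(1-\widetilde g(Y))=\CO(T^{-\infty})$ whenever $\supp\phi\subset\supp g$. Consequently
\begin{gather*}
i\hbar^{-1}[K,f(Y)]=-T^{-1}g(Y)Zg(Y)+\widetilde g(Y)\CO(T^{-2})\widetilde g(Y)+\CO(T^{-N-1}),\\
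\|(1-Q)g(Y)v_t\|=\|[g(Y),Q]v_t\|\lesssim T^{-1}\|\widetilde g(Y)v_t\|+T^{-N}.
\end{gather*}
Moreover $\<Zw,w\>\geq3c\|w\|^2-C\|w\|\|(1-Q)w\|$ for all $w$, and $\partial_tf(Y)=2cT^{-1}g(Y)^2$. It follows that
\[
\frac{d}{dt}\<f(Y)v_t,v_t\>+\frac cT\|g(Y)v_t\|^2\lesssim T^{-2}\|\widetilde g(Y)v_t\|^2+T^{-N-1}.
\]
Set $J(g)=T^{-1}\int_0^T\|g(Y)v_t\|^2dt$. Integrating over $[0,T]$, we get
\[
\|\one_{G\leq cT}v_T\|^2+J(g)\lesssim\|\one_{G\leq-cT/2}v\|^2+T^{-1}J(\widetilde g)+T^{-N}.
\]
The same inequality applies to $\widetilde g$, with a larger cut-off. After $N=2k$ iterations we obtain, for every $v=Qv$,
\[
\|\one_{G\leq cT}v_T\|\lesssim\|\one_{G\leq-cT/2}v\|+T^{-k}\|v\| .
\]
The result follows, since $\|\one_{|G|\geq cT/2}W_i\|\lesssim(\Lambda/T)^k$.
\end{proof}

\subsection{Commutator estimates}

We will have to vary the coefficients. We call \emph{medium} a smooth Hermitian matrix $F(x)$ such that
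\begin{equation}\label{med}
F\geq C^{-1}I,\qquad|\partial^\alpha F(x)|\leq C_\alpha\<x\>^{-|\alpha|},
\end{equation}
and we put $H_F=F^{-1/2}A(D)F^{-1/2}$. All the estimates of this subsection and of the next one are uniform when the constants in \eqref{med} are fixed. We often write $A$ for $A(D)$.

\begin{lemma}\label{smooth}
Let $F_\theta$ be a family of media which is smooth in $\theta$ with values in $L^\infty$, with bounded derivatives. For $f\in C_0^\infty(\R)$ supported in a fixed compact set,
\[
\big\|\partial_\theta^kf(H_{F_\theta}/\mu)\big\|\lesssim\|f\|_{C^{k+2}},
\]
uniformly for $\mu>0$.
\end{lemma}

\begin{proof}
We have $(H_F/\mu-z)^{-1}=F^{1/2}\mathcal RF^{1/2}$ with $\mathcal R=(A/\mu-zF)^{-1}$. Thus $\|\mathcal R\|\lesssim|\im z|^{-1}$ and $\partial_\theta\mathcal R=z\mathcal R(\partial_\theta F)\mathcal R$. For bounded $z$, the $k$-th derivative of the resolvent is therefore $\CO(|\im z|^{-k-1})$. We conclude with the Helffer--Sj\"ostrand formula
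\[
f(H_F/\mu)=\frac1\pi\int\overline\partial\widetilde f(z)(H_F/\mu-z)^{-1}L(dz),
\]
where $\widetilde f$ is an extension of $f$ with $|\overline\partial\widetilde f|\lesssim\|f\|_{C^{k+2}}|\im z|^{k+1}$.
\end{proof}

In the rest of Section \ref{slow}, $G=\frac12(x\cdot D+D\cdot x)$. Let $\psi\in C^\infty(\R)$ be even, non-decreasing on $[0,+\infty[$, constant near infinity, and equal to $|\tau|$ for $1/4\leq|\tau|\leq4$. We set
\[
K=\psi(H_F/\mu),\qquad \Pi_\mu=\one_{[1/3,3]}(K)=\one_{[1/3,3]}(|H_F|/\mu),\qquad\omega_F=F^{1/2}\,x\cdot\nabla(F^{-1/2}).
\]

\begin{lemma}\label{comm}
The operators $K$ and $f(H_F/\mu)$, $f\in C_0^\infty(\R)$, are of class $C^\infty(G)$, and their iterated commutators with $G$ are bounded uniformly for $\mu>0$. Moreover
\[
\Pi_\mu\,i[K,G]\,\Pi_\mu=K\Pi_\mu+\Pi_\mu X\Pi_\mu,\qquad\|X\|\lesssim\|\omega_F\Pi_\mu\|,
\]
and $X$ is compact if $\omega_F\Pi_\mu$ is compact.
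\end{lemma}

\begin{proof}
We have $e^{i\sigma G}H_Fe^{-i\sigma G}=H_{F_\sigma}$ with $F_\sigma(x)=e^\sigma F(e^\sigma x)$. The first assertion is thus a case of Lemma \ref{smooth}. Put $\widehat H=H_F/\mu$ and $R=(\widehat H-z)^{-1}$. Differentiating at $\sigma=0$ the formula for the resolvent used in the previous proof, we find
\[
i[R,G]=-\widehat HR^2+\widehat HR\,\omega_FR+R\,\omega_F^*\widehat HR .
\]
We insert this in the Helffer--Sj\"ostrand formula for $\psi-\psi(\infty)$. The first term gives $\widehat H\psi'(\widehat H)$, which equals $K$ on $\Ran\Pi_\mu$. Once multiplied on both sides by $\Pi_\mu$, the other two contain the factor $\omega_F\Pi_\mu$ or its adjoint.
\end{proof}

Let $\Pi_0(\xi)$ be the orthogonal projection on $\ker A(\xi)$, let $\Pi_1=I-\Pi_0$, and let $A^+(\xi)$ be the inverse of $A(\xi)$ on its range, extended by $0$ on its kernel. By \eqref{H1}, these matrices are smooth and homogeneous for $\xi\neq0$. The same letters denote the associated Fourier multipliers.

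To make up for the lack of ellipticity, we use a polynomial annihilator of $A$ (see Rai\c{t}\u{a} \cite{Ra} for general operators of constant rank). Let $\lambda_1(\xi),\dots,\lambda_m(\xi)$ be the non-zero eigenvalues of $A(\xi)$. As the sphere is connected and $A$ is odd, exactly half of them are negative. In particular $m$ is even. Their elementary symmetric functions are polynomials in $\xi$, so that
\[
A_0(\xi)=(-1)^{m/2}\prod_{j=1}^m\big(\lambda_j(\xi)-A(\xi)\big)=|\lambda_1\cdots\lambda_m|\,\Pi_0(\xi)
\]
is a homogeneous polynomial of degree $m$, with $A_0A=0$. The differential operator
\[
L_F=H_F^m+F^{1/2}A_0(D)F^{1/2}
\]
is uniformly elliptic. Indeed, both terms have a non-negative principal symbol, and a vector $e$ in the kernel of both satisfies $F^{-1/2}e\in\ker A(\xi)$ and $F^{1/2}e\perp\ker A(\xi)$, whence $e=0$. The second term vanishes on $\overline{\Ran H_F}$, and therefore
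\begin{equation}\label{ell}
L_F=H_F^m\quad\text{on }\overline{\Ran H_F}.
\end{equation}

\begin{lemma}\label{mom}
Let $f\in C_0^\infty(\R)$, $\varphi\in C_0^\infty(\R\setminus\{0\})$, $s\geq0$ and $k\in\N$. Uniformly for bounded $\mu>0$,
\[
\big\|\<\mu x\>^sf(H_F/\mu)\<\mu x\>^{-s}\big\|\lesssim1,\qquad\big\|G^k\varphi(H_F/\mu)\<\mu x\>^{-k}\big\|\lesssim1 .
\]
\end{lemma}

\begin{proof}
The finite speed of propagation gives $\|\<\mu x\>^se^{-itH_F}\<\mu x\>^{-s}\|\lesssim\<\mu t\>^s$. The first bound follows by Fourier inversion.

Let now $u=\varphi(H_F/\mu)\<\mu x\>^{-k}v$ and $\ell(x)=\frac12\min(\<x\>,\mu^{-1})$. By \eqref{ell}, $L_F^ku=H_F^{mk}u$. When the ball $B=B(x,\ell(x))$ is rescaled to unit size, the coefficients of $\ell^mL_F$ are bounded with all their derivatives. Hence, by interior elliptic regularity,
\[
\sum_{|\alpha|\leq k}\ell^{|\alpha|}\|\partial^\alpha u\|_{L^2(\frac12B)}\lesssim\|u\|_{L^2(B)}+\big\|(H_F/\mu)^{mk}u\big\|_{L^2(B)} .
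\]
We have $\<x\>\lesssim\<\mu x\>\ell(x)$. Summing over a covering by such balls with bounded overlap, we get
\[
\|G^ku\|\lesssim\|\<\mu x\>^ku\|+\big\|\<\mu x\>^k(H_F/\mu)^{mk}u\big\|,
\]
and the right hand side is $\CO(\|v\|)$ by the first bound.
\end{proof}

\subsection{Truncated media}

The parity of the dimension enters only through the following lemma.

\begin{lemma}\label{odd}
Let $d$ be odd. There exists a dyadic number $c_0\leq1$ with the following property. If $F=I$ outside $B_{4R}$ and $\mu=c_0/R$, then, for $f\in C_0^\infty(\R)$ supported in $[-2,2]$ and $N\in\N$,
\[
\big\|\one_{B_R}(H_F/\mu)f(H_F/\mu)e^{-itH_F}\one_{B_R}\big\|\lesssim\<\mu t\>^{-N}.
\]
The number $c_0$ and the implicit constants depend on $F$ only through the sup norms of $F$ and $F^{-1}$.
\end{lemma}

\begin{proof}
By scaling, we may take $R=1$. Let $\Omega=B_4$ and $u,v\in C_0^\infty(\Omega)$. Since $d-1$ is even and $\Pi_1(-\omega)=\Pi_1(\omega)$,
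\[
\<e^{-itA}\Pi_1u,v\>=\frac1{2(2\pi)^d}\int_{\mathbb S^{d-1}}\int_\R\big\<e^{-it\sigma A(\omega)}\Pi_1(\omega)\widehat u(\sigma\omega),\widehat v(\sigma\omega)\big\>\sigma^{d-1}\,d\sigma\,d\omega .
\]
Diagonalize $A(\omega)$ for each fixed $\omega$. By the Paley--Wiener theorem, the inner integral vanishes for $|t|>t_0=8/\min_{j,\omega}|\lambda_j(\omega)|$. This is the Huygens principle. Therefore, for $\im z>0$,
\[
X_0(z):=\one_\Omega z(A-z)^{-1}\one_\Omega=-\one_\Omega\Pi_0\one_\Omega+iz\int_0^{t_0}e^{itz}\one_\Omega e^{-itA}\Pi_1\one_\Omega\,dt,
\]
and the right hand side is an entire function.

Let $V=F-I$ and $X(z)=\one_\Omega z(A-zF)^{-1}\one_\Omega$. The resolvent identity reads $X(1-VX_0)=X_0$. The operator $1+V\Pi_0=\Pi_1+F\Pi_0$ has a uniformly bounded inverse on $L^2(\R^d)$, because it is triangular and $\Pi_0F\Pi_0\geq C^{-1}\Pi_0$. This inverse preserves $L^2(\Omega)$, since $V$ vanishes outside $\Omega$. So $1-VX_0(0)$ is invertible on $L^2(\Omega)$. By a Neumann series, $X$ has a bounded holomorphic extension $X_+$ to a disc $|z|<3c_0$. In the same way we obtain an extension $X_-$ from $\im z<0$.

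Since $z(H_F-z)^{-1}=H_F(H_F-z)^{-1}-1$, Stone's formula gives
\[
\one_\Omega H_Ff(H_F/c_0)e^{-itH_F}\one_\Omega=\frac1{2i\pi}\int e^{-it\tau}f(\tau/c_0)F^{1/2}\big(X_+(\tau)-X_-(\tau)\big)F^{1/2}d\tau .
\]
It remains to integrate by parts.
\end{proof}

When $d$ is even, we put $c_0=1$.

\subsection{The Mourre estimate}

Let $\zeta\in C_0^\infty(B_2;[0,1])$ be equal to $1$ on $B_1$. For $R\geq1$ and $|\theta|\leq1$, we define
\begin{equation}\label{fam}
E_R=I+\zeta(x/R)(E-I),\qquad E_{R,\theta}=E_R+\theta\,\delta R^\rho(E_{2R}-E_R).
\end{equation}
Thus the shell $R\leq|x|\leq4R$ is amplified to a size $\delta$ which does not depend on $R$. For $\delta$ small, these matrices satisfy \eqref{med} with constants independent of $R,\theta,\delta$. They equal $E$ on $B_R$ and $I$ outside $B_{4R}$. We say that the pair $(F,\mu)$ is \emph{admissible} if either $F=E$, or $F=E_{R,\theta}$ and $R\geq c_0/\mu$.

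\begin{proposition}\label{mourre}
There exist $\delta>0$ and a dyadic $\mu_0\leq c_0$ such that the following holds uniformly for the admissible pairs with $\mu\leq\mu_0$.

$i)$ We have $\Pi_\mu\,i[K,G]\,\Pi_\mu\geq\frac14\Pi_\mu$.

$ii)$ For $\varphi\in C_0^\infty(\R)$ supported in $\{1/2\leq|\tau|\leq2\}$, $N\in\N$ and $r>0$,
\begin{equation}\label{dyad}
\big\|\one_{B_r}\varphi(H_F/\mu)e^{-itH_F}\one_{B_r}\big\|\lesssim\Big\<\frac{\mu t}{\<\mu r\>}\Big\>^{-N}.
\end{equation}
\end{proposition}

\begin{proof}
$i)$ We have $F=E$ on the ball of radius $c_0/\mu$. Proposition \ref{int}, applied on this ball to $u=H_F^{-1}\Pi_\mu v$, gives
\begin{equation}\label{unc}
\|\one_{B_r}\Pi_\mu\|\lesssim(\mu r)^{d/2},\qquad r\geq1 .
\end{equation}
On the other hand $|\omega_F|\lesssim\<x\>^{-\rho}+\delta$. Hence $\|\omega_F\Pi_\mu\|\lesssim\delta+r^{-\rho}+(\mu r)^{d/2}$. We take $r=\mu^{-1/2}$, and $\delta,\mu_0$ small. The assertion then follows from Lemma \ref{comm}, since $K\Pi_\mu\geq\frac13\Pi_\mu$.

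$ii)$ We may suppose that $\supp\varphi\subset\pm[1/2,2]$. Choose $\widetilde\varphi,q\in C_0^\infty(\pm]1/3,3[)$, real, with $\widetilde\varphi\varphi=\varphi$ and $q\widetilde\varphi=\widetilde\varphi$. We have $e^{-itH_F}\varphi(H_F/\mu)=e^{\mp i\mu tK}\varphi(H_F/\mu)$. We apply Proposition \ref{hss} with
\[
\hbar=1,\quad Q=q(H_F/\mu),\quad W_1=\varphi(H_F/\mu)\one_{B_r},\quad W_2=\widetilde\varphi(H_F/\mu)\one_{B_r},\quad\Lambda=\<\mu r\> .
\]
Its hypotheses follow from $i)$ and Lemmas \ref{comm} and \ref{mom}.
\end{proof}

Decreasing $\mu_0$, we also assume that $\delta(c_0/\mu_0)^\rho\geq1$.

\subsection{Proof of Theorem \ref{low} and Corollary \ref{ex}}

Let $\chi_0\in C_0^\infty(]-2,2[)$ be real and equal to $1$ on $[-1,1]$, and put $\varphi_0(\tau)=\chi_0(\tau)-\chi_0(2\tau)$. The parameters $r,R,\mu$ are now dyadic. By \eqref{dyad} with $F=E$, the spectrum of $H$ is absolutely continuous in $0<|\tau|<2\mu_0$. The main point is to prove that, for $r\geq1$ and $\mu_r=\mu_0/r$,
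\begin{equation}\label{key}
\big\|\one_{B_r}\chi_0(H/\mu_r)\Pi_ce^{-itH}\one_{B_r}\big\|\lesssim(r/|t|)^\kappa .
\end{equation}

$\star$ \emph{First case: $d$ is even.} Let $\mu\leq\mu_r$. We apply Corollary \ref{two} to $Y(t)=H^{-2}\varphi_0(H/\mu)e^{-itH}$ with $\ell=c_0/\mu\geq r$, and we estimate the right hand side with \eqref{dyad} on $B_\ell$. This gives
\[
\big\|\one_{B_r}\varphi_0(H/\mu)e^{-itH}\one_{B_r}\big\|\lesssim(\mu r)^d\<\mu t\>^{-N}.
\]
Summing over $\mu\leq\mu_r$, we obtain \eqref{key}.

$\star$ \emph{Second case: $d$ is odd.} For a medium $F$, put $S_F(t)=H_F\chi_0(H_F/\mu_r)e^{-itH_F}$, and let $R_*=c_0/\mu_r\geq r$. Since $E_R\to E$ in $L^\infty$, Lemma \ref{smooth} shows that
\begin{equation}\label{tel}
\partial_t^2S_E=\partial_t^2S_{E_{R_*}}+\sum_{R\geq R_*}\partial_t^2\big(S_{E_{2R}}-S_{E_R}\big).
\end{equation}
By Lemma \ref{odd}, the first term satisfies
\begin{equation}\label{base}
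\big\|\one_{B_r}\partial_t^2S_{E_{R_*}}(t)\one_{B_r}\big\|\lesssim\mu_r^3\<\mu_rt\>^{-\kappa-3}\lesssim r^\kappa|t|^{-\kappa-3}.
\end{equation}

Fix $R\geq R_*$. For $c_0/R\leq\mu\leq\mu_r$, let $\phi_\mu=\chi_0$ if $\mu=c_0/R$ and $\phi_\mu=\varphi_0$ otherwise, so that $\chi_0(\tau/\mu_r)=\sum_\mu\phi_\mu(\tau/\mu)$. With $H_\theta=H_{E_{R,\theta}}$ and $\ell=c_0/\mu\in[r,R]$, we set
\[
Z_\theta(t)=H_\theta\,\phi_\mu(H_\theta/\mu)e^{-itH_\theta}.
\]
For all $j$ and $N$, uniformly for $|\theta|\leq1$, we have
\[
\big\|\one_{B_\ell}\partial_t^jZ_\theta\one_{B_\ell}\big\|\lesssim\mu^{j+1}\<\mu t\>^{-N},\qquad\big\|\partial_\theta^2\partial_t^jZ_\theta\big\|\lesssim\mu^{j+1}\<\mu t\>^4 .
\]
The first bound is Lemma \ref{odd} if $\mu=c_0/R$ and \eqref{dyad} otherwise. The second one is Lemma \ref{smooth}, applied to $f(\tau)=\tau^{j+1}\phi_\mu(\tau)e^{-i\mu t\tau}$. Now, every $C^2$ function $y$ on $[-1,1]$ with values in a Banach space satisfies
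\[
\sup\|y'\|\lesssim\sup\|y\|+\big(\sup\|y\|\,\sup\|y''\|\big)^{1/2}.
\]
As $N$ is arbitrary, it follows that $\|\one_{B_\ell}\partial_\theta\partial_t^jZ_\theta\one_{B_\ell}\|\lesssim\mu^{j+1}\<\mu t\>^{-N}$ for all $N$.

By \eqref{fam}, $E_R$ corresponds to $\theta=0$ and $E_{2R}$ to $\theta_R=\delta^{-1}R^{-\rho}\leq1$. The difference $Y_{R,\mu}=Z_{\theta_R}-Z_0$ therefore satisfies
\[
\big\|\one_{B_\ell}\partial_t^jY_{R,\mu}\one_{B_\ell}\big\|\lesssim R^{-\rho}\mu^{j+1}\<\mu t\>^{-N}.
\]
Both media coincide with $E$ on $B_\ell$. So Corollary \ref{two} applies to $Y_{R,\mu}$ and gives
\[
\big\|\one_{B_r}\partial_t^2Y_{R,\mu}\one_{B_r}\big\|\lesssim(\mu r)^dR^{-\rho}\mu^3\<\mu t\>^{-N}.
\]
We have $S_{E_{2R}}-S_{E_R}=\sum_\mu Y_{R,\mu}$. We sum first over $R\geq c_0/\mu$, which yields a factor $\mu^\rho$, and then over $\mu$. With \eqref{tel} and \eqref{base}, we get
\[
\big\|\one_{B_r}H^3\chi_0(H/\mu_r)e^{-itH}\one_{B_r}\big\|\lesssim r^\kappa|t|^{-\kappa-3}+r^d\sum_\mu\mu^{\kappa+3}\<\mu t\>^{-N}\lesssim r^\kappa|t|^{-\kappa-3}.
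\]
By absolute continuity, $H^j\chi_0(H/\mu_r)\Pi_ce^{-itH}$ tends weakly to $0$ as $t\to\pm\infty$, for every $j\geq0$. Three integrations from $t=\pm\infty$ prove \eqref{key}.

$\bullet$ \emph{The weights.} There are $\log_2r$ values of $\mu$ in $]\mu_r,\mu_0]$. For each of them, the right hand side of \eqref{dyad} is $\CO((r/|t|)^\kappa)$. Together with \eqref{key}, this gives
\[
\big\|\one_{B_r}\chi_0(H/\mu_0)\Pi_ce^{-itH}\one_{B_r}\big\|\lesssim(1+\log r)(r/|t|)^\kappa .
\]
We split both weights into dyadic shells of radii $r_1,r_2$, and use this bound with $r=\max(r_1,r_2)$. The resulting series converges because $s>\kappa$. This proves \eqref{main} for the function $\chi_0(\cdot/\mu_0)$, and then for $\chi\chi_0(\cdot/\mu_0)$ by Lemma \ref{mom}.

$\bullet$ \emph{The intermediate frequencies.} By a partition of unity, it remains to work near $\pm\mu$, for an arbitrary fixed $\mu>0$ and $F=E$. By \eqref{ell}, $\Pi_\mu$ maps $L^2$ into the Sobolev space of order $m$. As $\omega_E\to0$ at infinity, $\omega_E\Pi_\mu$ is compact. Lemma \ref{comm} is thus a Mourre estimate for $K$ on $]1/3,3[$, with a compact remainder. By the virial theorem, $K$ has finitely many eigenvalues there, counted with multiplicity. This completes the proof of the first assertion of Theorem \ref{low}.

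Cattaneo, Graf and Hunziker \cite[Theorem 1.4]{CaGrHu} have proved that, under such a Mourre estimate, the eigenvectors belong to $D(G^k)$ as soon as $k+2$ commutators are bounded. Hence the projection $\Pi$ on $\ker(K-1)$ is of class $C^\infty(G)$, and $G^k\Pi$ is bounded for all $k$. The operator $K'=K+\Pi$ does not have the eigenvalue $1$, and $[K',G]-[K,G]$ is compact. For a small enough interval $J$ around $1$, we thus have $\one_J(K')=\one_J(K)\Pi_c$ and
\[
\one_J(K')\,i[K',G]\,\one_J(K')\geq\tfrac14\one_J(K').
\]
We apply Proposition \ref{hss} to $K'$ as in the proof of \eqref{dyad}, with $W_1=(1-\Pi)\varphi(H/\mu)\<x\>^{-k}$, $\supp\varphi\subset\pm J$, and $W_2$ of the same form. This gives
\[
\big\|\<x\>^{-k}e^{-itH}\varphi(H/\mu)\Pi_c\<x\>^{-k}\big\|\lesssim\<t\>^{-k}
\]
for all $k\in\N$, and for all real $k\geq0$ by interpolation. Theorem \ref{low} is proved.

We turn to Corollary \ref{ex}. The Maxwell equations have the form \eqref{sys}, with $A(\xi)(e,b)=(-\xi\times b,\xi\times e)$, which has rank $4$. For elasticity, $A(\xi)$ acts on a vector $u$ and a symmetric matrix $\sigma$ by $A(\xi)(u,\sigma)=-(\sigma\xi,\frac12(\xi\otimes u+u\otimes\xi))$. It has rank $2d$, and the blocks of $E$ are the density and the inverse of the stiffness tensor. This proves $i)$ and $ii)$.

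For $iii)$, take $A(\xi)(u,w)=(\xi\cdot w,u\xi)$ and $E=\diag(\beta^{-2},\Gamma^{-1})$. Then $H^2$ is block diagonal with first block $P$. Since $P$ has no eigenvalue (see \cite{BoHa12,BoBu}), $\cos(t\sqrt P)\chi(P)$ is the first diagonal block of $e^{-itH}\chi(H^2)\Pi_c$. This gives the first estimate. By \eqref{unc} and $d\geq2$, we have
\[
\int_0^\infty e^{-\varepsilon t}\<x\>^{-s}\cos(t\sqrt P)\chi(P)\<x\>^{-s}dt=\<x\>^{-s}\frac{\varepsilon\chi(P)}{P+\varepsilon^2}\<x\>^{-s}\longrightarrow0
\]
as $\varepsilon\to0$. Thus $\int_0^t=-\int_t^\infty$ for the weighted cosine, and the second estimate follows.

\section{High frequency estimates}\label{shigh}

\subsection{The escape function}

Let $S(M)$ be the class of symbols such that $|\partial_x^\alpha\partial_\xi^\beta a|\lesssim M\<x\>^{-|\alpha|}\<\xi\>^{-|\beta|}$, and let $\Psi_h(M)$ be the corresponding class of semiclassical Weyl operators. Denote by $\mathcal N_\eta$ the set of triples $(x,\xi,e)$ where $e$ is a unit vector in the range of $\one_{[1-\eta,1+\eta]}(p(x,\xi))$. By \eqref{H1}, $\xi$ is bounded on $\mathcal N_{1/10}$. For a real scalar function $a$, we write
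\[
\dot a=\<\{p,a\}e,e\>,\qquad\{p,a\}=\partial_\xi p\cdot\partial_xa-\partial_xp\cdot\partial_\xi a .
\]

Escape functions were used by G\'erard and Martinez \cite{GeMa} for scalar operators. For matrix Schr\"odinger operators, Jecko \cite{Je} has shown that a scalar escape function gives the non-trapping resolvent estimate (see also \cite{DuFeJe} on the relation with the rays). We obtain one from \eqref{H3} by a duality argument which goes back to Sullivan \cite{Su}.

\begin{proposition}\label{esc}
Assume \eqref{H1}--\eqref{H3}. There exist $\eta>0$ and a real scalar symbol $a\in S(\<x\>)$, compactly supported in $\xi$, such that $\dot a\geq3/4$ on $\mathcal N_\eta$.
\end{proposition}

\begin{proof}
$\bullet$ We first show that, for every compact set $\mathcal K\subset\Sigma$, there is $a_1\in C_0^\infty(\R^{2d})$ such that $da_1(w)\cdot v\geq1$ on the compact set $\mathcal G=\{(w,v);\ w\in\mathcal K,\ v\in\mathcal V(w)\}$.

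If not, the linear space of the functions $da(w)\cdot v$ does not meet the open cone of positive functions in $C(\mathcal G)$. By the Hahn--Banach theorem, it is annihilated by a probability measure on $\mathcal G$. Let $\nu$ be the projection of this measure on $\mathcal K$, and $V(w)$ the conditional mean of $v$. Then $\dive(V\nu)=0$ and, by convexity, $V(w)\in\mathcal V(w)$ for $\nu$-almost every $w$.

We use the superposition principle \cite[Theorem 8.2.1]{AmGiSa}: for a bounded Borel vector field, a narrowly continuous curve of probability measures solving the continuity equation is the family of marginals of a probability measure on the integral curves. We apply it to the constant curve $\nu$ on $[-T,T]$. Almost every integral curve then stays in $\mathcal K$ and satisfies $\dot\gamma\in\mathcal V(\gamma)$ almost everywhere. These curves are uniformly Lipschitz, and $\mathcal V$ has a closed graph and convex values. A limit as $T\to\infty$ is therefore a bounded generalized ray, in contradiction with \eqref{H3}.

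$\bullet$ We now deal with large $x$. All the following inequalities are meant on $\mathcal N_{1/10}$. Let $q=x\cdot\xi$ and $y=\<x\>$. Since $\{p,q\}=p-x\cdot\partial_xp$, there are $R_0,C_1$ such that $\dot q\geq3/4$ for $|x|\geq R_0$, and $|\dot y|\leq C_1$ everywhere. Put $\varepsilon_0=1/(8C_1)$ and take $0\leq\phi\in C_0^\infty(]\varepsilon_0,2\varepsilon_0[)$ with integral $1$. We choose $M$ so large that the functions $q_\pm^\varepsilon=\pm q+\varepsilon y-M$ are negative for $|x|\leq R_0$ and $\varepsilon\leq2\varepsilon_0$. We set
\[
a_2=\int\big((q_+^\varepsilon)_+-(q_-^\varepsilon)_+\big)\phi(\varepsilon)\,d\varepsilon=y\,g\Big(\frac{q-M}y\Big)-y\,g\Big(\frac{-q-M}y\Big),
\]
where $g(u)=\int(u+\varepsilon)_+\phi(\varepsilon)d\varepsilon$ is smooth. The second expression shows that $a_2\in S(\<x\>)$ after a cut-off in $\xi$. The first one gives
\[
\dot a_2\geq\frac12\int\big(\one_{q_+^\varepsilon>0}+\one_{q_-^\varepsilon>0}\big)\phi(\varepsilon)\,d\varepsilon .
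\]
Thus $\dot a_2\geq0$ everywhere, and $\dot a_2\geq1/2$ when $\varepsilon_0y>M$.

$\bullet$ Take $a_1$ associated to $\mathcal K=\Sigma\cap\{\varepsilon_0y\leq M\}$, and $a=a_1+Ca_2$ with $C$ large. Then $\dot a\geq1$ on $\mathcal N_0$ and on $\mathcal N_{1/10}\cap\{\varepsilon_0y>M\}$. We conclude by compactness.
\end{proof}

\subsection{Proof of Theorems \ref{glob} and \ref{high}}

Since $m$ is even, every $\varphi\in C_0^\infty(\R\setminus\{0\})$ can be written $\varphi(\tau)=f_1(\tau^m)\tau+f_2(\tau^m)\tau^2$ with $f_j\in C_0^\infty(]0,+\infty[)$. By \eqref{ell}, the resolvents of $L_E$ and of $H^m$ agree on $\overline{\Ran H}$. Hence
\[
\varphi(hH)=f_1(h^mL_E)\,hH+f_2(h^mL_E)\,h^2H^2 .
\]
The operator $L_E$ is elliptic and self-adjoint. By the functional calculus (see \cite[Chapter 8]{DiSj}), $\varphi(hH)$ belongs to $\Psi_h(\<\xi\>^{-\infty})$, and its principal symbol is $\varphi(p)$.

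Let $G_h$ be the Weyl quantization of the symbol $a$ of Proposition \ref{esc}. It is essentially self-adjoint by Nelson's commutator theorem, with comparison operator $\<x\>$. Since $a$ is scalar, each commutator with $G_h$ gains a factor $h$ and preserves the order. Thus
\[
\ad_{G_h}^j\varphi(hH)=\CO(h^j),\qquad G_h^k\varphi(hH)\<x\>^{-k}=\CO(1).
\]

Let $K_h=\psi_1(hH)$, where $\psi_1\in C_0^\infty(]0,+\infty[)$ is real and $\psi_1(\tau)=\tau$ near $[1-\eta,1+\eta]$. Let $q_1\in C_0^\infty(]1-\eta,1+\eta[)$ be real and equal to $1$ on $[1-\eta/2,1+\eta/2]$. Differentiating the identity $(\psi_1(p)-p)q_1(p)=0$, we see that
\[
q_1(p)\{\psi_1(p),a\}q_1(p)=q_1(p)\{p,a\}q_1(p)\geq\tfrac34q_1(p)^2 .
\]
The sharp G{\aa}rding inequality for systems \cite[Theorem 18.6.14]{Ho} then gives
\[
q_1(hH)\,i[K_h,G_h]\,q_1(hH)\geq\tfrac34h\,q_1(hH)^2-Ch^2 .
\]
For $Q=q(hH)$ with $q$ real and $qq_1=q$, and for $h$ small, this implies $Q\,i[K_h,G_h]\,Q\geq\frac h2Q^2$. We apply Proposition \ref{hss} with $\hbar=h$ and $\Lambda=1$, and we interpolate. For $\varphi\in C_0^\infty(]1-\eta/4,1+\eta/4[)$, $s\geq0$ and $h\leq h_0$, we obtain
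\begin{equation}\label{hf}
\big\|\<x\>^{-s}e^{-itH}\varphi(\pm hH)\<x\>^{-s}\big\|\lesssim\<t\>^{-s}.
\end{equation}
For the sign $-$, one uses the symbol $a(x,-\xi)$ and the fact that $p$ is odd in $\xi$.

Choose $\lambda>1$ and such a $\varphi$ with $\sum_{j\in\mathbb Z}\varphi(\lambda^{-j}\tau)=1$ for $\tau>0$. Put $h_j=\lambda^{-j}$ and define $\chi$ by $1-\chi(\tau)=\sum_\pm\sum_{h_j\leq h_0}\varphi(\pm h_j\tau)$. Let $\widetilde\varphi\in C_0^\infty(]0,+\infty[)$ be real with $\widetilde\varphi\varphi=\varphi$, and put $\Phi_j=\widetilde\varphi(\pm h_jH)$. We have $\Phi_j\<x\>^{-s}=\<x\>^{-s}(\Phi_j+\CO(h_j))$. So \eqref{hf} implies
\[
\big|\big\<e^{-itH}\varphi(\pm h_jH)\<x\>^{-s}u,\<x\>^{-s}v\big\>\big|\lesssim\<t\>^{-s}\big(\|\Phi_ju\|+h_j\|u\|\big)\big(\|\Phi_jv\|+h_j\|v\|\big).
\]
Since $\sum\|\Phi_ju\|^2\lesssim\|u\|^2$, Theorem \ref{high} follows from the Cauchy--Schwarz inequality.

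In particular, $\chi=1$ at every eigenvalue of $H$. Hence the eigenvalues are bounded and $\Pi_c=\chi(H)\Pi_c+1-\chi(H)$. Theorem \ref{glob} now follows from Theorem \ref{low}.

\section{Optimality}\label{sopt}

We prove here Theorem \ref{opt}.

$\star$ \emph{First case: $d$ is even.} We take $E=I$. In polar coordinates, integrations by parts in the radial variable give
\[
\<e^{-itA}\Pi_1f,f\>=\frac{(d-1)!}{(2i\pi t)^d}\int_{\mathbb S^{d-1}}\big\<A^+(\omega)^d\widehat f(0),\widehat f(0)\big\>d\omega+\CO(t^{-d-1}).
\]
As $A^+(\omega)^d$ is non-negative and non-zero, the integral is positive for a suitable $f$.

$\star$ \emph{Second case: $d$ is odd.} We build a medium which returns a sequence of echoes. Let $\Theta$ be the convolution kernel of $i(A-i)^{-1}$. Away from the origin it solves $(A-i)\Theta=0$, and hence the elliptic equation $(A^m+A_0(D)-i^m)\Theta=0$. So it is real analytic there. It is not supported at the origin, since its Fourier transform is bounded and not constant. Thus there is $y_0\neq0$ such that $\Theta(y_0)\neq0$ and $\Theta(-y_0)\neq0$. The Hermitian matrices span all matrices. We can therefore find a Hermitian $V\in C_0^\infty(\R^d\setminus\{0\})$, supported near $y_0$, such that
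\[
J=\int\Theta(-y)V(y)\Theta(y)\,dy\neq0 .
\]
Fix $f,g\in C_0^\infty(B_1)$ with $\<J\int f,\int g\>=1$. We define
\[
E^{(k)}=I+\varepsilon\sum_{j=1}^kR_j^{-\rho}V(x/R_j),\qquad E=\lim_{k\to\infty}E^{(k)},
\]
where the $R_j$ are chosen below. They are large enough for the supports of the terms to be disjoint from one another and from $B_1$.

For $\varepsilon$ small, independently of the $R_j$, these media satisfy \eqref{H1}--\eqref{H3} by Remark \ref{rem}. They have no non-zero eigenvalue, by Lemma \ref{comm} and the virial theorem. Let $u(t)=\<e^{-itH}\Pi_cf,g\>$, and let $u_k(t)$ be the same quantity for $E^{(k)}$. Their derivatives are uniformly bounded and do not involve $\Pi_c$. By the finite speed of propagation, there is $a>0$ such that
\begin{equation}\label{fs}
u_{k-1}'(t)=u_k'(t)=u'(t)\qquad\text{for }0\leq t\leq aR_k .
\end{equation}

Suppose that $R_1,\dots,R_{k-1}$ are fixed, and let $R=R_k\to\infty$. Put $z=i/R$, $T_j=z(A-zE^{(j)})^{-1}$ and $W=E^{(k)}-E^{(k-1)}$. The operators $T_j$ are uniformly bounded. The Laplace transform and the resolvent identity give
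\[
I_k:=\int_0^\infty e^{-t/R}(u_{k-1}'-u_k')\,dt=\big\<(T_k-T_{k-1})f,g\big\>=\big\<(W+WT_kW)T_{k-1}f,T_{k-1}^*g\big\> .
\]
Let $V'=E^{(k-1)}-I$. As in the proof of Lemma \ref{odd}, $T_{k-1}f=T_0f_z$, where $f_z$ is supported in a fixed ball and converges in $L^2$ to $f_0=(1+V'\Pi_0)^{-1}f$. The kernel of $T_0$ is $R^{-d}\Theta(\cdot/R)$. Hence, uniformly for $y\in\supp V$,
\[
R^d(T_{k-1}f)(Ry)\to\Theta(y)\int f_0,\qquad R^d(T_{k-1}^*g)(Ry)\to\Theta(-y)^*\int g_0,
\]
with $g_0=(1+V'\Pi_0)^{-1}g$. It follows that
\[
I_k=\varepsilon R^{-\kappa}\Big(\Big\<J\int f_0,\int g_0\Big\>+o(1)\Big).
\]
Take $0\leq\sigma<d/2<\sigma+\rho$. The multiplier $\Pi_0$ is bounded on $\<x\>^{-\sigma}L^2$ (see Section \ref{sint}), and $|V'|\lesssim\varepsilon\<x\>^{-\rho}$. So $\|f_0-f\|_{L^1}=\|V'\Pi_0f_0\|_{L^1}\lesssim\varepsilon$ uniformly in $k$, and likewise for $g_0$. We fix $\varepsilon$ small. Then $|I_k|\geq\frac\varepsilon2R_k^{-\kappa}$ as soon as $R_k$ is large enough.

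On the other hand, \eqref{fs} and an integration by parts give
\[
|I_k|\leq2\sup_{t\geq aR_k}|u(t)|+2\sup_{t\geq aR_k}|u_{k-1}(t)|+CR_ke^{-aR_{k+1}/R_k}.
\]
The medium $E^{(k-1)}$ satisfies \eqref{H2} for every $\rho$, so $u_{k-1}(t)=\CO(t^{-\infty})$ by Theorem \ref{glob}. If the sequence $R_k$ grows fast enough, each of the last two terms is at most $\frac\varepsilon8R_k^{-\kappa}$. Then $\sup_{t\geq aR_k}|u(t)|\geq\frac\varepsilon8R_k^{-\kappa}$ for all $k$, and Theorem \ref{opt} is proved.

\section{Interior estimates}\label{sint}

We show in this section that a wave of frequency $1/R$ with no static part cannot concentrate on a ball of radius $r\ll R$. This is a large scale regularity estimate, in the spirit of Avellaneda and Lin \cite{AvLi}.

We use one result of harmonic analysis, due to Stein \cite{St}. A Fourier multiplier which is homogeneous of degree $0$ and smooth away from the origin is bounded on $L^2_\sigma=\<x\>^{-\sigma}L^2$ for $|\sigma|<d/2$. For $\gamma>0$, we set
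\[
[v]_\gamma=\sup_{r\geq1}r^{-\gamma}\|v\|_{L^2(B_r)}.
\]
The endpoint $\gamma=d/2$ in the next lemma is what makes our rates sharp.

\begin{lemma}\label{stat}
Let $0<\gamma\leq d/2$. If $w\in\Ran\Pi_1$ and $v=\Pi_1E^{-1}w$, then $[w]_\gamma\lesssim[v]_\gamma$.
\end{lemma}

\begin{proof}
For $f\in L^2$, let $Sf$ be the unique element of $\Ran\Pi_1$ such that $\Pi_1E^{-1}Sf=\Pi_1f$. The operator $S$ is bounded and self-adjoint on $L^2$, and
\[
S=\Pi_1+\Pi_1(I-E^{-1})S .
\]
Let $0\leq\sigma<d/2$. By this identity and \eqref{H2}, if $S$ maps $L^2_\sigma$ into $L^2_{\sigma'}$ for some $\sigma'\geq0$, then it maps $L^2_\sigma$ into $L^2_{\min(\sigma,\sigma'+\rho)}$. Hence $S$ is bounded on $L^2_\sigma$, and on $L^2_{-\sigma}$ by duality.

Now $w=v+S(I-E^{-1})v$. Choosing $0\leq\sigma<\gamma<\sigma+\rho$, we obtain
\[
[w-v]_\gamma\lesssim\|\<x\>^{-\sigma}(w-v)\|\lesssim\|\<x\>^{-\sigma-\rho}v\|\lesssim[v]_\gamma .\qedhere
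\]
\end{proof}

\begin{proposition}\label{int}
Let $1\leq r\leq R$. Assume that $H^ku\in L^2(B_R)$ for $0\leq k\leq d+1$, where $H$ acts in the sense of distributions. Then
\[
\|Hu\|_{L^2(B_r)}\lesssim\Big(\frac rR\Big)^{d/2}\sum_{k=0}^{d+1}R^{k-1}\|H^ku\|_{L^2(B_R)}.
\]
\end{proposition}

\begin{proof}
We prove by induction on $j=0,\dots,d$ the same estimate with the exponent $j/2$ and the sum restricted to $k\leq j+1$. The case $j=0$ is obvious. Suppose it holds for some $j<d$, and put $\gamma=(j+1)/2$. We may assume that $r\leq R/4$ and that $\sum_{k\leq j+2}R^{k-1}\|H^ku\|_{L^2(B_R)}=1$.

Let $u_0=E^{-1/2}u$, $u_1=E^{1/2}Hu$ and $u_2=E^{1/2}H^2u$, so that $Au_0=u_1$ and $AE^{-1}u_1=u_2$. The induction hypothesis, applied to $Hu$, gives
\begin{equation}\label{ind}
\|u_2\|_{L^2(B_{r'})}\lesssim R^{-1}(r'/R)^{\gamma-1/2},\qquad1\leq r'\leq R .
\end{equation}
Let $\vartheta=\zeta(2x/R)$ and $w=A(\vartheta u_0)$. Then $w\in\Ran\Pi_1$, $\|w\|\lesssim1$, and $w=u_1$ on $B_{R/2}$. Since $\Pi_1=A^+A$, the function $v=\Pi_1E^{-1}w$ is given by
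\[
v=A^+(\vartheta u_2)+A^+\big([A,\vartheta]E^{-1}u_1\big)+\Pi_1\big(E^{-1}[A,\vartheta]u_0\big).
\]
The kernel of $A^+$ is $\CO(|x|^{1-d})$, and that of $\Pi_1$ is $\CO(|x|^{-d})$ away from the origin. The matrix $[A,\vartheta]$ is $\CO(R^{-1})$ and vanishes on $B_{R/2}$. So the last two terms are pointwise $\CO(R^{-d/2})$ on $B_{R/4}$.

In the first term, we split $\vartheta u_2$ into its restrictions to $B_{2r}$ and to dyadic shells of radii $r'\leq R$. Young's inequality for the first piece, the Cauchy--Schwarz inequality for the others, and \eqref{ind} give
\[
\|A^+(\vartheta u_2)\|_{L^2(B_r)}\lesssim\sum_{r\leq r'\leq R}\Big(\frac r{r'}\Big)^{d/2}\Big(\frac{r'}R\Big)^{\gamma+1/2}\lesssim\Big(\frac rR\Big)^\gamma,
\]
because $\gamma\leq d/2$. Thus $\|v\|_{L^2(B_r)}\lesssim(r/R)^\gamma$ for $1\leq r\leq R/4$. As $\|v\|\lesssim1$, we get $[v]_\gamma\lesssim R^{-\gamma}$. Lemma \ref{stat} then gives $[w]_\gamma\lesssim R^{-\gamma}$, which completes the induction.
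\end{proof}

\begin{corollary}\label{two}
Let $1\leq r\leq\ell$. Let $Y(t)$ be a finite sum of operators $f(H_F)e^{-itH_F}$, where each $f$ belongs to $C_0^\infty(\R)$ and each medium $F$ equals $E$ on $B_\ell$. Then, with a constant depending only on $A$ and $E$,
\[
\big\|\one_{B_r}\partial_t^2Y(t)\one_{B_r}\big\|\lesssim\Big(\frac r\ell\Big)^d\sum_{j=0}^{2d+2}\ell^{j-2}\big\|\one_{B_\ell}\partial_t^jY(t)\one_{B_\ell}\big\| .
\]
\end{corollary}

\begin{proof}
For every $v\in L^2$, we have $H^kYv=(i\partial_t)^kYv$ on $B_\ell$. Proposition \ref{int} thus gives, for any bounded operator $X$,
\[
\big\|\one_{B_r}\partial_tY\,X\big\|\lesssim\Big(\frac r\ell\Big)^{d/2}\sum_{k=0}^{d+1}\ell^{k-1}\big\|\one_{B_\ell}\partial_t^kY\,X\big\| .
\]
The derivatives of $Y(t)$ and of $Y(-t)^*$ have the same form as $Y$. We apply this inequality to $\partial_tY$ with $X=\one_{B_r}$. We then take adjoints and apply it again to each term, with $X=\one_{B_\ell}$.
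\end{proof}

\end{document}
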